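\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\vep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\Lip}{\mathrm{Lip}}

\begin{document}

\title[Polynomial decay of correlations along curves]{Polynomial decay of correlations along curves in the moduli space and application to nibbled ellipses and rational polygons}
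\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
No translation flow is mixing. We show that correlations nevertheless decay at a polynomial rate, through all times, once their absolute values are averaged along a curve in the moduli space. For analytic curves satisfying a twist condition, this happens exactly when a Diophantine condition on the periods holds. As an application, the billiard flow on every nibbled ellipse converges to equilibrium, with a polynomial rate away from a countable set of caustics. We also obtain a polynomial rate in every rational polygon whose angles have least common denominator $5$ or at least $7$. In particular, these polygonal billiards are polynomially weakly mixing in almost every direction.
\end{abstract}

\maketitle

\section{Billiards on nibbled ellipses and convergence to equilibrium}

Fix $0<b<a$ and consider the confocal conics
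\[\mathcal C_\lambda:\quad \frac{x^2}{a-\lambda}+\frac{y^2}{b-\lambda}=1.\]
A \emph{nibbled ellipse} is a table $\mathcal D$ whose boundary in each quadrant is a staircase of arcs of ellipses and hyperbolae from this family; the precise definition is \cite[(1.1)]{Fr}. These tables belong to the pseudo-integrable billiards of Dragovi\'c and Radnovi\'c \cite{DR}. The unit speed billiard flow $(b_t)$ preserves the Liouville measure $\mu$ on $S^1\mathcal D$. It also preserves each set $\mathcal S_s$ of vectors with caustic $\mathcal C_s$. We put $\mathcal S_I=\bigcup_{s\in I}\mathcal S_s$ and denote by $Ef$ the conditional expectation of $f$ with respect to the connected components of the sets $\mathcal S_s$.

Fr\k{a}czek \cite{Fr} proved that for almost every $s$ the flow is uniquely ergodic on these components. Hence the time averages of $f\circ b_t$ converge to $Ef$. Our aim is to remove the time average and to give a rate.

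\begin{theorem}\label{thm:main}
For every nibbled ellipse $\mathcal D$ there is a closed countable set $\mathscr E\subset[0,a]$ with the following property. For every compact $I\subset[0,a]\setminus\mathscr E$ which is a finite union of intervals there are $C,\delta>0$ such that
\[\Big|\int_{\mathcal S_I}(f\circ b_t)\,\overline g\,d\mu-\int_{\mathcal S_I}Ef\,\overline{Eg}\,d\mu\Big|\le C\,t^{-\delta}\|f\|_{\Lip}\|g\|_{\Lip}\]
for all $t\ge1$ and all Lipschitz $f,g:S^1\mathcal D\to\C$ vanishing over $\partial\mathcal D$. Consequently, $f\circ b_t\to Ef$ weakly as $t\to\infty$ for every $f\in L^2(\mu)$.
\end{theorem}

On components of genus at least two we prove more: the absolute value can be taken on each invariant surface separately. For a flow $(\varphi_t)$ preserving a probability measure, write
\[\Cor(f,g;t)=\int (f\circ\varphi_t)\,\overline g-\int f\int\overline g.\]
A subscript will indicate the flow. For polygons the stronger statement reads as follows.

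\begin{theorem}\label{thm:poly}
Let $P$ be a polygon whose angles are rational multiples of $\pi$ with least common denominator equal to $5$ or at least $7$. Let $\Cor_\theta$ refer to the flow in direction $\theta$ on the unfolding of $P$. There are $C,\delta>0$ such that, for all Lipschitz $f,g$ on the unfolding and all $t\ge 1$,
\[\int_0^{2\pi}|\Cor_\theta(f,g;t)|\,d\theta\le C\,t^{-\delta}\|f\|_{\Lip}\|g\|_{\Lip}.\]
\end{theorem}

No assumption is made on the side lengths of $P$. The next two consequences use the rate.

\begin{corollary}\label{cor:main}
Consider a nibbled ellipse, or a polygon as in Theorem~\ref{thm:poly}.
\begin{itemize}
\item[$(i)$] Let $(t_k)$ be any real sequence with $\inf_{k\neq l}|t_k-t_l|>0$. For almost every initial condition $z$, the points $b_{t_k}z$ are equidistributed in the invariant surface containing $z$.
\item[$(ii)$] Let $f,g$ be as in the corresponding theorem. On almost every invariant surface of genus at least two, $T^{-1}\int_0^T|\Cor(f,g;t)|\,dt=O(T^{-\delta'})$ for some $\delta'>0$.
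\end{itemize}
\end{corollary}

Averaging over the parameter is unavoidable, since translation flows are never mixing \cite{Ka}. Weak convergence of $f\circ b_t$ is called \emph{Keplerian shear} by Thomine \cite{Th}. He establishes it for a class of integrable systems and records Boshernitzan's conjecture that it holds for the geodesic flow on every translation surface. Chaika and Hubert \cite{CH} proved equidistribution of large circles on typical surfaces along radii of density one. Weak mixing is due to Avila and Forni \cite{AF} for almost every surface, and to Arana-Herrera, Chaika and Forni \cite{ACF} for rational billiards. Polynomial weak mixing was proved for almost every surface by Forni \cite{Fo22} and by Bufetov and Solomyak \cite{BS}. These higher genus results average over time or discard a set of times, and the quantitative ones do not apply to a prescribed billiard table.

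Our exponent $\delta$ is not effective, because the proof uses \cite{EMM}. We claim no rate near $\mathscr E$ and no result for wave fronts issued from a single point.

\subsection{Change of variables}\label{sec:change}
Let $\lambda_1\in[b,a]$ and $\lambda_2\le b$ be the elliptic coordinates. The coordinates $\sigma_s$ of \cite{DR,Fr} turn the region swept by $\mathcal S_s$ into a polygon with horizontal and vertical sides. Its unfolding has local coordinates $(\xi_1,\xi_2)$ with
\[|d\xi_i|=\frac{|d\lambda_i|}{\sqrt{(a-\lambda_i)(b-\lambda_i)(s-\lambda_i)}}.\]
In them the billiard flow has velocity $2(1,1)/(\lambda_1-\lambda_2)$. The variable speed is irrelevant for unique ergodicity, but it matters for correlations. We therefore use the closed forms
\begin{equation}\label{eq:action}
dx=\tfrac14(d\xi_1-d\xi_2),\qquad dy=\tfrac12\big((\lambda_1-s)\,d\xi_1+(s-\lambda_2)\,d\xi_2\big).
\end{equation}
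Here $dy$ is the restriction of the Liouville form. The form $dx\wedge dy=\frac18(\lambda_1-\lambda_2)\,d\xi_1\wedge d\xi_2$ does not vanish for $s\ne b$, and $d\mu$ is proportional to $dx\,dy\,ds$. Thus \eqref{eq:action} defines a translation structure whose unit speed vertical flow is exactly $(b_t)$. As $s$ varies we get analytic curves in the moduli space.

In Section~\ref{sec:surf} we state a criterion for decay of correlations along such curves. It is proved in Sections~\ref{sec:rec}--\ref{sec:decay} and applied to billiards in Section~\ref{sec:bill}.

\section{Translation surfaces}\label{sec:surf}

Let $X$ be a closed surface of genus $\mathsf g\ge2$. Let $J\ni s\mapsto q(s)$ be a real-analytic curve in a stratum of marked translation surfaces, where $J$ is a compact interval. Denote by $\Sigma$ the set of singularities, by $x(s)+iy(s)\in H^1(X,\Sigma;\C)$ the periods, and by $(\varphi^s_t)$ the vertical flow. We use the same letters $x,y$ for the absolute classes. Let $\Omega$ be the intersection form. Every $v\in H^1(X;\R)$ has a unique decomposition
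\begin{equation}\label{eq:dec}
v=a_v(s)x(s)+b_v(s)y(s)+r_v(s),\qquad \Omega(r_v,x)=\Omega(r_v,y)=0.
\end{equation}

\begin{definition}\label{def:twist}
The curve is \emph{twisting} if for every $s\in J$:
\begin{itemize}
\item[$(i)$] $x'(s)$ has the same strict sign on all cycles carried by the upward vertical flow of $q(s)$, that is, on asymptotic cycles of invariant measures and on vertical saddle connections;
\item[$(ii)$] $y(s)$ belongs to the linear span of $\{x(s'):s'\in J\}$.
\end{itemize}
It is \emph{Diophantine} if there are $c,A>0$ such that $\max_{s\in J}\|r_m(s)\|\ge c\|m\|^{-A}$ for every non-zero $m\in H^1(X;\Z)$.
\end{definition}

Condition $(i)$ is the positivity condition of Minsky and Weiss \cite{MW14}, on which \cite{Fr} is also based. The circle of rotations of a fixed surface, studied in \cite{KMS}, is always twisting.

Locally in $s$, the surfaces $q(s)$ share a triangulation by saddle connections. We identify them by piecewise affine maps, which gives a meaning to Lipschitz functions on $X\times J$. Let $\Cor_s$ refer to $(\varphi_t^s)$ with normalized area.

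\begin{theorem}\label{thm:crit}
A twisting analytic curve is Diophantine if and only if there are $C,\delta>0$ such that
\begin{equation}\label{eq:crit}
\int_J|\Cor_s(f,g;t)|\,ds\le C\,t^{-\delta}\|f\|_{\Lip}\|g\|_{\Lip}
\end{equation}
for all $t\ge1$ and all Lipschitz $f,g:X\times J\to\C$.
\end{theorem}

\begin{remark}
Necessity is easy. Put $\e(u)=\exp(2\pi iu)$. Let $m\neq0$ be integral, with $\vep=\max_J\|r_m\|$ small. Represent $r_m(s)$ by a closed form $\rho_s$ depending linearly on it, and set $f=\e(\int a_m\,dx+b_m\,dy+\rho_s)$. Then $\|f\|_{\Lip}=O(\|m\|)$, and integration by parts shows that $f$ has mean $O(\vep)$. Its autocorrelation has modulus at least $1/2$ up to time $c/\vep$. So \eqref{eq:crit} forces $\vep\ge c\|m\|^{-2/\delta}$.
\end{remark}

The proof of sufficiency has three steps. First, the spectral measures are spread out at almost all scales (Proposition~\ref{prop:spread}). Second, such a measure has very few large Fourier coefficients (Lemma~\ref{lem:DJ}). Third, a large correlation at time $t$ produces a large Fourier coefficient, and different parameters produce different ones (Lemma~\ref{lem:rel}).

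\subsection{Approximation by horocycles}
From now until the end of Section~\ref{sec:decay}, the curve is twisting and Diophantine. By analyticity both properties pass to subintervals, so we may shrink $J$. After an analytic change of parameter, $J=[0,1]$, the sign in Definition~\ref{def:twist} is positive, and $\Omega(x,x')$ is constant.

By \cite[Theorems 1.1 and 1.2]{MW14}, the marked surfaces with a given vertical measured foliation are parametrized by the classes positive on all carried cycles. Hence the segment from $x+iy$ to $x+ix'$ lifts to a path starting at $q(s)$. We denote its endpoint by $p(s)$. Put
\[g_\tau=\begin{pmatrix}2^\tau&0\\0&2^{-\tau}\end{pmatrix},\quad h_u=\begin{pmatrix}1&u\\0&1\end{pmatrix},\quad q_n(s)=g_nq(s),\quad p_n(s)=g_np(s).\]
Logarithms are to base $2$. An \emph{interval of level $n$} is an interval $\Theta=[i4^{-n},(i+1)4^{-n})\subset J$; its left endpoint is $s_\Theta$. Constants in $\lesssim$ may depend on the curve and on the compact sets and parameters fixed at that point. A quantity is \emph{exponentially small} if it is $O(2^{-\alpha N})$ for some $\alpha>0$.

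Let $\|\cdot\|_{n,s}$, or simply $\|\cdot\|_n$, be the Hodge norm of $q_n(s)$. We extend it to homology and to exterior powers. The following facts are standard, see \cite[\S2]{Fo02}. The decomposition \eqref{eq:dec} is orthogonal, $\|x\|_n\asymp2^{-n}$ and $\|y\|_n\asymp2^n$. The norm of a class changes by a factor at most $2$ between consecutive levels. If $q_n(s)$ lies in a compact set $K$, there is $c=c(K)>0$ with
\begin{equation}\label{eq:gap}
2^{c-1}\|r_v\|_n\le\|r_v\|_{n+1}\le2^{1-c}\|r_v\|_n.
\end{equation}

\begin{lemma}\label{lem:dist}
The following hold uniformly in $n\geq0$.
\begin{itemize}
\item[$(i)$] The marked surfaces $q_n(s)$ and $p_n(s)$ are bi-Lipschitz equivalent.
\item[$(ii)$] If $|s-s'|\le4^{-n}$, then $q_n(s)$ and $q_n(s')$ are bi-Lipschitz equivalent with constant $1+O(4^n|s-s'|)$. The same holds for $p_n$.
\item[$(iii)$] If $0\le k\le n$ and $|u|\le1$, then $p_{n+k}(s+4^{-n}u)$ and $g_kh_up_n(s)$ are bi-Lipschitz equivalent.
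\item[$(iv)$] Suppose that a straight segment with fixed starting point and fixed holonomy $v$ runs into no singularity of $q(s)$ for $s$ in an interval. Then its endpoint moves with speed $O(1+|v|)$.
\end{itemize}
\end{lemma}

\begin{proof}
Conjugation by $g_n$ multiplies the upper right entry of a matrix by $4^n$ and does not increase the other entries. The surfaces $q(s)$ and $p(s)$ are related by boundedly many piecewise affine maps preserving $dx$, and for these maps that entry vanishes. This gives $(i)$. The identification of $q(s)$ with $q(s')$ has derivative $I+O(|s-s'|)$, which gives $(ii)$. The piecewise affine map from $h_vp(s)$ to $p(s+v)$ has upper right entry $O(v^2)$, which gives $(iii)$. In $(iv)$, the position of the endpoint in its triangle is the initial position plus $v$ plus a sum of $O(1+|v|)$ edge vectors.
\end{proof}

\begin{lemma}\label{lem:remez}
Let $\mathcal V$ be a finite-dimensional space of analytic functions on $J$. There is $\beta_0>0$ such that, for $F\in\mathcal V\setminus\{0\}$, every interval $\Theta\subset J$ and every $\vep>0$,
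\[|\Theta|\max_\Theta|F'|\lesssim\max_\Theta|F|,\qquad \big|\{s\in\Theta:|F(s)|\le\vep\max_\Theta|F|\}\big|\lesssim\vep^{\beta_0}|\Theta|.\]
\end{lemma}

\begin{proof}
By compactness there is $k$ with $\sum_{i\le k}|F^{(i)}(s)|\gtrsim\max_J|F|$ for all $s$ and $F$. On a short interval, rescaled to unit length, $F$ therefore agrees with its Taylor polynomial of degree $k$ up to a small relative $C^1$ error. The first inequality follows. So does a lower bound on one of the first $k+1$ derivatives $F,\dots,F^{(k)}$ on each of boundedly many subintervals, and this gives the second.
\end{proof}

By applying linear functionals, we can use this lemma for vector-valued functions and any seminorm.

Let $\sys$ be the length of a shortest saddle connection. The non-divergence theorem \cite[Theorem 6.3]{MW02} gives $\alpha_0>0$ such that, for all surfaces $p$ of area $\asymp 1$ and all $k\ge0$,
\begin{equation}\label{eq:MW}
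|\{u\in[0,1]:\sys(g_kh_up)<\vep\}|\lesssim\big(\vep/\min(1,2^k\sys p)\big)^{\alpha_0}.
\end{equation}

\begin{remark}\label{rem:thick}
By \eqref{eq:MW}, every such surface is moved into a fixed compact set by an element of $SL_2(\R)$ of norm $O(1/\sys)$. Hence, for a constant $C$:
\begin{itemize}
\item the diameter is $\lesssim\sys^{-C}$;
\item non-zero integral multivectors have norm $\gtrsim\sys^C$;
\item a closed curve of length $\ell$ has norm $\lesssim\ell\sys^{-C}$;
\item every $v\in H^1(X;\R)$ has a smooth closed representative which vanishes near $\Sigma$ and has $C^1$ norm $\lesssim\|v\|\sys^{-C}$.
\end{itemize}
\end{remark}

\section{Recurrence and growth along the curve}\label{sec:rec}

The martingale arguments in this section follow the approach of \cite{CE,FSU}.

\begin{lemma}\label{lem:sub}
Let $\xi\ne0$ belong to an exterior power of $H^1(X;\R)$.
\begin{itemize}
\item[$(i)$] There is $C=C(\mathsf g)$ such that $\int_0^1\log\|\xi\|_{g_\tau h_up}\,du\ge\log\|\xi\|_p-C$ for all $p$ and $\tau\ge0$.
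\item[$(ii)$] For every $\vep>0$ there is $\alpha>0$ such that, uniformly in $\xi$ and in the interval $\Theta$ of level $n$,
\[|\{s\in\Theta:\|\xi\|_{n+k,s}\le2^{-\vep k}\|\xi\|_{n,s_\Theta}\}|\lesssim2^{-\alpha k}|\Theta|.\]
\end{itemize}
\end{lemma}

\begin{proof}
Put $\Phi(u+i4^{-\tau})=\log\|\xi\|_{g_\tau h_up}$. This function is Lipschitz for the hyperbolic metric. It is subharmonic, because the period map is holomorphic and $\log\|\xi\|$ is geodesically convex on Siegel space. Thus $\phi(v)=\int_0^1\Phi(u+iv)\,du$ satisfies
\[\phi''(v)\ge-\int_0^1\Phi_{uu}(u+iv)\,du\ge-C/v.\]
Hence $\phi'(v)\le C+C\log(1/v)$ for $v\le1$, and $(i)$ follows.

For $(ii)$, divide the levels into blocks of a large fixed length $T$. On each block consider the increment of $\log\|\xi\|$, with norms taken at the left endpoints of the intervals containing $s$. The increments are $O(T)$. By $(i)$ and Lemma~\ref{lem:dist}, after the first block their conditional expectations are at least $-C$. Take $T\gg C/\vep$ and apply Azuma's inequality.
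\end{proof}

Let $\mathcal M$ be an affine invariant submanifold of least dimension containing $p(J)$, and let $\nu$ be its invariant probability measure. Let $H\subset H^1(X;\R)$ be the sum of the Galois conjugates of the absolute part of its tangent space along $p(J)$. The space $H$ is rational and extends to a flat bundle over the smooth part of $\mathcal M$ \cite[Theorem 1.5]{Wr}. The Kontsevich--Zorich cocycle has no zero exponent on $H$ \cite[Corollary 1.3]{Fi}. By Definition~\ref{def:twist}$(ii)$, the space $H$ contains $x(s)$ and $y(s)$. Put
\[G_T(p)=\min_{0\ne v\in H}\int_0^1\log\frac{\|v\|_{g_Th_up}}{\|v\|_p}\,du.\]

\begin{lemma}\label{lem:exp}
There are $\chi_1>0$ and a finite union $\mathcal N$ of proper affine invariant submanifolds of $\mathcal M$ with the following property. For every compact $F\subset\mathcal M\setminus\mathcal N$ and all large $T$, we have $G_T\ge\chi_1T$ on $F$.
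\end{lemma}

\begin{proof}
Let $\chi_0$ be the least positive exponent on $H$. For $\nu$-almost every $p$, the point $h_up$ is Oseledets regular for almost every $u$. Fix such a $p$ and a vector $0\neq v\in H$. Lemma~\ref{lem:sub}$(i)$, applied on all subintervals of $[0,1]$, shows that the exponent of $v$ at $h_up$ is non-negative for almost every $u$. For these $u$, the vector $v$ is outside the stable space, so all nearby vectors grow uniformly at rate at least $\chi_0$. Fatou's lemma and compactness of the unit sphere give $\liminf G_T(p)/T\ge\chi_0$.

Since $G_T\ge-C$, for a large $T_1$ there is a continuous compactly supported function $\phi$ with $0\le\phi\le G_{T_1}+C$ on $\mathcal M$ and $\int\phi\,d\nu\ge C+2$. By \cite[Theorem 2.11]{EMM}, there is a finite union $\mathcal N$ of proper affine invariant submanifolds such that
\[\frac1T\int_0^T\!\!\int_0^1\phi(g_\tau h_up)\,du\,d\tau\ge\int\phi\,d\nu-1\]
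for all large $T$, uniformly on compact subsets of $\mathcal M\setminus\mathcal N$. We include the self-intersection locus of $\mathcal M$ in $\mathcal N$.

For $v\in H$ let $\Psi(\tau)=\int_0^1\log\|v\|_{g_\tau h_up}\,du$. Then
\[\Psi(\tau+T_1)-\Psi(\tau)\ge\int_0^1G_{T_1}(g_\tau h_up)\,du-O(4^{-\tau}(\tau+T_1)).\]
Integration over $\tau\in[0,T]$ gives $T_1G_T(p)\ge T-O(T_1^2)$.
\end{proof}

\begin{proposition}\label{prop:rec}
There is $\beta>0$ with $\sup_n\int_J\sys(p_n(s))^{-\beta}ds<\infty$. Moreover, for every $\vep>0$ there is a compact $F\subset\mathcal M\setminus\mathcal N$ such that
\[\big|\{s\in J:\#\{n\le N:p_n(s)\notin F\}>\vep N\}\big|\]
is exponentially small.
\end{proposition}

\begin{proof}
We adapt the height function of \cite{EMM} to the curve. For a relative class $v$ let $|v|_p=\sup|v(\gamma)|/|\gamma|$, the supremum being over saddle connections of $p$. We use three facts from \cite[\S2]{AGY} and \cite[\S\S4--5]{AG}.
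\begin{itemize}
\item The $|\cdot|_p$-ball of a fixed small radius about the periods of $p$ lifts to the marked stratum, and the norms at its points are uniformly comparable.
\item For real $v$, the function $\tau\mapsto2^\tau|v|_{g_\tau p}$ is non-decreasing.
\item Suppose also that $\Omega(v,\operatorname{Im}p)=0$. Given a compact set and $R>1$, this function gains a factor $R$ on every orbit segment that spends enough time in the compact set.
\end{itemize}
In such a ball, $\mathcal N$ is a union of slices by subspaces $W\otimes\C$ with $W$ real. We call these $W$ the \emph{sheets} at $p$. A sheet remains a sheet along any path on which its distance stays small. The number of sheets is bounded on compact sets, and $g\in SL_2(\R)$ changes distances by a factor at most $\|g\|^2$. By Remark~\ref{rem:thick}, there are only boundedly many sheets within distance $c\sys(p)^2$ of $p$.

For $\Theta$ of level $n$ put $\sys\Theta=\sys p_n(s_\Theta)$ and
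\[d(\Theta,W)=2^n\max_{s\in\Theta}\dist(x(s),W),\]
using the norm of $p_n(s_\Theta)$. Lemma~\ref{lem:remez} and Taylor's formula give, for $s\in\Theta$,
\begin{equation}\label{eq:sheet}
\dist(p_n(s),W\otimes\C)\lesssim d(\Theta,W)\lesssim\dist(p_n(s),W\otimes\C)+4^{-n}.
\end{equation}
Let $d(\Theta)$ be the minimum of a small constant and of $d(\Theta,W)$ over the sheets at $p_n(s_\Theta)$. It is positive by the minimality of $\mathcal M$. For small $\beta$ and large $\Lambda$ define
\[V(\Theta)=d(\Theta)^{-\beta}(\sys\Theta)^{-\beta}+\Lambda(\sys\Theta)^{-3\beta}.\]

Let $n\ge T$, let $s$ be uniform in $\Theta$, and let $\Theta'\ni s$ have level $n+T$. By \eqref{eq:MW} and Lemma~\ref{lem:dist}, uniformly in $T$,
\begin{equation}\label{eq:drift}
\E(\sys\Theta')^{-j\beta}\lesssim2^{-j\beta T}(\sys\Theta)^{-j\beta}+1\qquad(j=1,2,3).
\end{equation}

Consider a sheet $W$ for $\Theta'$ with $d(\Theta',W)\le c_T(\sys\Theta)^2$, where $c_T$ is small. By Lemma~\ref{lem:remez}, it is one of the boundedly many sheets with $d(\Theta,W)\le c(\sys\Theta)^2$. Take a shortest representative $v$ of $x(s)$ modulo $W$ at level $n+T$. Since $W$ contains a class close to $x(s)$, we can arrange $\Omega(v,x'(s))=0$ at the cost of a bounded factor. The last two facts then give
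\[d(\Theta',W)\gtrsim R(s)\,\varrho(s)\,d(\Theta,W),\qquad\varrho(s)=\frac{2^n\dist(x(s),W)}{d(\Theta,W)}.\]
Here $R(s)\ge1$ is the gain on $[n,n+T]$. If $\sys\Theta$ is bounded below, then $R\to\infty$ in probability as $T\to\infty$, by \eqref{eq:MW}. Also $\E\varrho^{-4\beta}\lesssim1$ by Lemma~\ref{lem:remez}. By H\"older's inequality, these sheets contribute to $\E[d(\Theta')^{-\beta}(\sys\Theta')^{-\beta}]$ at most
\[C\,d(\Theta)^{-\beta}\,(\E R^{-4\beta})^{1/4}\,\big(2^{-\beta T}(\sys\Theta)^{-\beta}+1\big).\]
For large $T$ this is at most $\frac12d(\Theta)^{-\beta}(\sys\Theta)^{-\beta}$: use the last factor when $\sys\Theta$ is small, and the preceding factor otherwise. The remaining sheets contribute $O_T((\sys\Theta)^{-3\beta})$. Choosing $\Lambda$ large and using \eqref{eq:drift}, we get
\[\E V(\Theta')\le\tfrac12V(\Theta)+C.\]
In particular, the expectations of $V$ stay bounded. This proves the first claim.

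For large $R_0$, the function $V+R_0$ is multiplied in conditional mean by at most $3/4$ when $V\ge4R_0$, and by at most $1+C/R_0$ otherwise. So $V\ge4R_0$ occurs at more than $\vep L$ of $L$ steps with probability $\lesssim(3/4)^{\vep L}(1+C/R_0)^L$. By \eqref{eq:sheet}, for large $n$ the bound $V<4R_0$ confines $p_n(s),\dots,p_{n+T}(s)$ to a compact subset of $\mathcal M\setminus\mathcal N$. The second claim follows.
\end{proof}

\begin{proposition}\label{prop:growth}
There are $\chi,\vep_0\in(0,1)$ such that for every compact $F\subset\mathcal M\setminus\mathcal N$ there is $\alpha>0$ with the following property. Let $\Theta$ have level $n$, let $v\in H$ and let $L\ge1$. The set of $s\in\Theta$ such that
\[\#\{j\in[n,n+L]:p_j(s)\notin F\}\le\vep_0L\quad\text{and}\quad\|r_v(s)\|_{n+L}<2^{\chi L}\|r_v(s)\|_n\]
has measure $\lesssim2^{-\alpha L}|\Theta|$.
\end{proposition}

\begin{proof}
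Write $r=r_v$ and $D=\max_\Theta\|r\|_n$, and let $c$ be the constant of \eqref{eq:gap} for the levels in $F$. By Lemma~\ref{lem:remez}, we may discard the $s$ with $\|r(s)\|_n<2^{-c\vep_0L}D$. For the other $s$ in our set and $n+3\vep_0L\le j\le n+L$, inequality \eqref{eq:gap} gives
\[\|r(s)\|_j\gtrsim2^{n-j+c\vep_0L}D.\]
On the interval of level $j$ containing $s$, the vector $r$ varies by $O(2^{n-j}D)$ in this norm. So for large $L$ it is constant there, up to an arbitrarily small relative error.

Choose a large $T$ for which Lemma~\ref{lem:exp} applies to $\bigcup_{|u|\le1}h_uF$. For a block $[j,j+T]$, freeze $r$ at the left endpoint of the interval of level $j$; if it vanishes there, take any non-zero vector of $H$. Let $Y_j$ be the increment of the logarithm of its norm, defined as in Lemma~\ref{lem:sub}. For our $s$, the increment of $\log\|r(s)\|$ on the block is $Y_j+O(1)$. The conditional expectation of $Y_j$ is always at least $-C$. It is at least $\chi_1T-C$ if $p_j(s)\in F$.

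For one of the $T$ residue classes of $j$, at most $\vep_0L/T$ blocks start outside $F$. Apply Azuma's inequality to each class. Outside a set of relative measure $O(2^{-\alpha L})$, the total increment of $\log\|r(s)\|$ is at least $(\chi_1-O(\vep_0)-O(1/T))L$. This exceeds $\chi_1L/2$ if $\vep_0$ is small and $T$ is large.
\end{proof}

\section{Spectral measures}\label{sec:spec}

Fix $f$ with $\|f\|_{\Lip}\le1$ and with mean zero on every $q(s)$. No constant will depend on $f$. Let $\sigma_s$ be its spectral measure, so that $\langle f\circ\varphi^s_t,f\rangle=\int\e(\lambda t)\,d\sigma_s(\lambda)$. The \emph{mass} of a set of pairs $(s,\lambda)$ is its measure for $d\sigma_s(\lambda)\,ds$. A level $n$ is \emph{$M$-atomic} at $\lambda$ for a measure $\sigma$ if
\[\sigma\big(B(\lambda,2^{-n-M})\big)\ge\tfrac12\,\sigma\big(B(\lambda,2^{-n})\big).\]

\begin{proposition}\label{prop:spread}
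For every $\theta>0$ there is $M$ such that the set of $(s,\lambda)$ with more than $\theta N$ $M$-atomic levels in $[0,N]$ has exponentially small mass.
\end{proposition}

We work with the smoothed masses
\[S_n(\lambda)=S^s_n(\lambda)=\int\frac{d\sigma_s(\lambda')}{1+4^n(\lambda'-\lambda)^2}.\]
They decrease in $n$, and $S_n(\lambda)\asymp S_n(\lambda')$ if $|\lambda-\lambda'|\lesssim2^{-n}$. Let $D=(2\pi i)^{-1}\partial_y$. The spectral theorem and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:test}
|\langle f,u\rangle|\le S_n(\lambda)^{1/2}\big(\|u\|_2+2^n\|(D-\lambda)u\|_2\big).
\end{equation}
Suppose that $\mathcal B\subset\R$ has $O(1)$ points in every interval of length $2^{-n}$. Summing the kernels gives
\begin{equation}\label{eq:sum}
\sum_{\lambda\in\mathcal B}S_n(\lambda)\lesssim1,\qquad\sum_{\lambda\in\mathcal B,\ |\lambda-\lambda_0|\lesssim2^{-j}}S_n(\lambda)\lesssim S_j(\lambda_0)\quad(j\le n).
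\end{equation}
The next two lemmas rest on the fact that $f$ varies by only $O(2^{-n})$ along horizontal segments of bounded length in $q_n(s)$.

\begin{lemma}\label{lem:stab}
If $q_n(s)$ lies in a fixed compact set and $|s-s'|\le4^{-n}$, then $S^{s'}_n(\lambda)\lesssim S^s_n(\lambda)+4^{-n}$ for all $\lambda$.
\end{lemma}

\begin{proof}
After a subdivision, we may assume that $4^n|s-s'|$ is small. Fix $\ell>0$ much smaller than the systole and set
\[U^s(z)=\int_0^\ell\!\!\int_0^\ell\Big|\int_u^{u'}\e(-2^n\lambda v)f(\varphi^s_{2^nv}z)\,dv\Big|^2du\,du'.\]
By the spectral theorem, $\int_XU^s\asymp S^s_n(\lambda)$.

Almost every vertical segment of length $\ell$ in $q_n(s')$ can be slid horizontally by $0$ or $\pm3\ell$, without meeting $\Sigma$, to a position at distance at least $\ell$ from $\Sigma$. On starting points, this is a piecewise translation $z\mapsto z'$ of multiplicity at most three. By Lemma~\ref{lem:dist}$(ii)$, the segment from $z'$ meets no singularity as the parameter moves from $s'$ to $s$. By Lemma~\ref{lem:dist}$(iv)$, the two operations change the values of $f$ on the segment by $O(2^{-n})$. Hence $U^{s'}(z)\lesssim U^s(z')+4^{-n}$, and we integrate in $z$.
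\end{proof}

Call a level $n$ \emph{$\gamma$-flat} at $\lambda$ if $S_{n+1}(\lambda)\ge(1-\gamma)S_n(\lambda)$. The following is a version of Veech's criterion \cite{Ve} at a single scale.

\begin{lemma}\label{lem:veech}
For every compact $K$ and all small $\eta>0$ there is $\gamma>0$ with the following property. Suppose that $q_n(s)\in K$, that $n$ is $\gamma$-flat at $\lambda$, and that $S_n(\lambda)\ge\gamma^{-1}4^{-n}$. Then:
\begin{itemize}
\item[$(i)$] $\|m-\lambda y\|_n\le\eta$ for some $m\in H^1(X;\Z)$;
\item[$(ii)$] if $\rho$ is a closed form of sup norm at most $\eta$ on $q_n(s)$ and $\lambda\,dy+\rho$ has integer periods, then $|\langle f,\e(\int\lambda\,dy+\rho)\rangle|^2\gtrsim S_n(\lambda)$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a sequence of such data with $\gamma\to0$ and with convergent surfaces $q_n(s)$. We suppress the index. Put $\tau=2^n(\lambda'-\lambda)$. Flatness gives
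\[\int\frac{\min(1,\tau^2)}{1+\tau^2}\,d\sigma_s(\lambda')\lesssim\gamma S_n(\lambda).\]
Let $f_1$ be the spectral projection of $f$ to $\{|\tau|\le\gamma^{1/4}\}$. Then $f-f_1$ contributes $o(S_n(\lambda))$ to $S_n(\lambda)$, and $\|f_1\|_2^2\sim S_n(\lambda)$. The unit vector $F=f_1/\|f_1\|_2$ satisfies $\|F\circ\varphi_{2^nu}-\e(2^n\lambda u)F\|_2\to0$ uniformly for $|u|\le1$. In particular, $|F|^2$ does not concentrate at $\Sigma$.

Let $\psi$ be a smooth bump function with integral one and small support. The function
\[\int\psi(u)\,\e(-2^n\lambda u)\,f\circ\varphi_{2^nu}\,du\]
differs from $f_1$ by $o(\|f_1\|_2)$ in $L^2$. Outside a small neighbourhood of $\Sigma$, its horizontal derivative on $q_n(s)$ is $O(2^{-n})=o(\|f_1\|_2)$. Thus, on every closed rectangle disjoint from $\Sigma$, the function $F$ is asymptotically a multiple of $\e(\lambda y)$.

Choose integral classes $m_0$ with $\lambda y-m_0$ bounded. Along a subsequence, these differences have closed representatives $\xi$ converging uniformly to a form $\xi_\infty$. Along a further subsequence, the functions $F\cdot\e(\int\xi-\lambda\,dy)$ converge in $L^2$. The limit is non-zero and is locally a multiple of $\e(\int\xi_\infty)$. Hence $\xi_\infty$ has integer periods, which proves $(i)$.

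This also shows that $F$ is asymptotically a multiple of $\e(\int\lambda\,dy+\rho_0)$ with $\rho_0\to0$. For small $\eta$, any $\rho$ as in $(ii)$ is cohomologous to $\rho_0$, so the two functions differ by an almost constant phase. Therefore $(ii)$ holds for $f_1$. By \eqref{eq:test} applied to $f-f_1$, it holds for $f$.
\end{proof}

The next lemma is the central estimate. When $\lambda y$ comes close to an integral class and stays close, the associated approximate eigenfunction oscillates horizontally at a scale where $f$ does not. It therefore carries little of the spectral measure.

\begin{lemma}\label{lem:run}
Let $\vep>0$ be small in terms of $\chi$, and let $K$ be compact. There is $c>0$ with the following property. Suppose that $q_j(s)\in K$ for $j=n$ and for all but $2\vep L$ levels $j\in[n,n+L]$. Let $m\in H^1(X;\Z)$ satisfy
\[2^{-\vep L}\lesssim\|m-b_my\|_n\lesssim1,\qquad\|r_m\|_n\lesssim2^{-\chi L}.\]
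Then $S_{n+L}(b_m)\lesssim2^{-cL}S_n(b_m)+4^{\vep L-n}$.
\end{lemma}

\begin{proof}
We may take $L$ large. Then $2^{n-\vep L}\lesssim|a_m|\lesssim2^n$. For $n\le j\le n+\chi L/2$ we have $\|r_m\|_j\lesssim2^{-\chi L/2}$ and $\sys q_j(s)\gtrsim2^{-2\vep L}$. Remark~\ref{rem:thick} gives a representative $\rho_j$ of $r_m$ with $C^1$ norm $\lesssim2^{C\vep L-\chi L/2}$ on $q_j(s)$. Put
\[e_j=\e\Big(\int a_m\,dx+b_m\,dy+\rho_j\Big),\]
integrating from a fixed base point.

We have $\partial_xe_n=2\pi i(a_m+\rho_n(\partial_x))e_n$. Integrate by parts against $f$, and apply \eqref{eq:test} to $2^{-n}\rho_n(\partial_x)e_n$. This gives
\[|\langle f,e_n\rangle|\lesssim2^{\vep L-n}+2^{C\vep L-\chi L/2}S_n(b_m)^{1/2}.\]
The form $\rho_{j+1}-\rho_j$ is exact, and its primitive is bounded by its sup norm times the diameter. So \eqref{eq:test} at level $j$ gives
\[|\langle f,e_{j+1}-e_j\rangle|\lesssim2^{C\vep L-\chi L/2}S_n(b_m)^{1/2}.\]
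Summing, we obtain for all $j$ in this range
\begin{equation}\label{eq:overlap}
|\langle f,e_j\rangle|^2\lesssim4^{\vep L-n}+2^{-\chi L/2}S_n(b_m).
\end{equation}

Fix $\eta$ and $\gamma$ for $K$ as in Lemma~\ref{lem:veech}. At least $\chi L/8$ levels $j\in[n+\chi L/4,n+\chi L/2]$ have $q_j(s)\in K$. At these levels, $a_m\,dx+\rho_j$ has sup norm at most $\eta$. If none of them is $\gamma$-flat at $b_m$, then $S_{n+L}(b_m)\le(1-\gamma)^{\chi L/8}S_n(b_m)$. If one of them is, then Lemma~\ref{lem:veech} gives $S_j(b_m)\lesssim4^{-j}+|\langle f,e_j\rangle|^2$, and we conclude by \eqref{eq:overlap}.
\end{proof}

\begin{lemma}\label{lem:flat}
For every $\theta>0$ there is $\gamma>0$ such that the set of $(s,\lambda)$ with more than $\theta N$ $\gamma$-flat levels in $[0,N]$ has exponentially small mass.
\end{lemma}

\begin{proof}
We choose the parameters in the following order. First take $\vep_1\ll\theta$ and then $\vep\ll\vep_1$. By Proposition~\ref{prop:rec}, choose $F$ so that, outside an exponentially small set of $s$, at most $\vep\theta N/16$ levels $j\le N$ have $p_j(s)\notin F$. We discard that set. Finally take $\eta$ small, and $\gamma$ from Lemma~\ref{lem:veech}.

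Since $\int\lambda^2d\sigma_s\lesssim1$, we may assume $|\lambda|\le\Lambda:=2^{\vep_1N/2}$. The $\lambda$ in this range with $S_j(\lambda)<\gamma^{-1}4^{-j}$ have measure $\lesssim\Lambda2^{-j}$. We discard them for every $j\ge\theta N/2$.

Call $j\in[\theta N/2,N]$ \emph{resonant} if $p_j(s)\in F$ and $\|m-\lambda y\|_j\le\eta$ for an integral $m$. For small $\eta$ this forces $m\in H$, because $H$ is rational and locally constant over the compact set $F$. By Lemma~\ref{lem:veech}, it suffices to bound the mass of the pairs with at least $\theta N/4$ resonant levels. The \emph{run} of a resonant level $j$ is the longest interval $[j_0,j]$, with $j_0\ge0$, on which $\|m-\lambda y\|\le1$.

\smallskip\noindent\textbf{Runs starting below $\vep_1N$.}
For such a run, $\|m\|_0\lesssim2^{\vep_1N}$. Suppose that $m\ne0$. By the Diophantine condition and Lemma~\ref{lem:remez},
\[\|r_m(s)\|_0\ge2^{-A\vep_1N-\chi\theta N/4}\]
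outside an exponentially small set of $s$. Apply Propositions~\ref{prop:rec} and~\ref{prop:growth} on $[0,j]$, with a compact set depending only on $\vep_0$. They give $\|r_m(s)\|_j>1$ outside another such set, which contradicts resonance. The exponents here do not depend on $\vep_1$. For small $\vep_1$ we can therefore sum over $j$ and over the $O(2^{2\mathsf g\vep_1N})$ classes $m$.

If $m=0$, then $|\lambda|\lesssim2^{-\theta N/2}$. Since $\langle f,1\rangle=0$, Lemma~\ref{lem:veech}$(ii)$ with $\rho=0$ shows that a level $i$ in $F$ can be $\gamma$-flat at $0$ only if $S_i(0)\lesssim4^{-i}$. Hence $S_{\lfloor\theta N/2\rfloor}(0)$ is exponentially small, and these $\lambda$ can also be discarded.

\smallskip\noindent\textbf{Reduction to passages.}
Starting from the top, cover the resonant levels by disjoint runs. Each has length at least $\log(1/\eta)-1$. Remove the runs in which the proportion of levels outside $F$ exceeds $\vep/2$; they contain at most $\theta N/8$ levels. Shorten each remaining run so that it starts in $F$. We obtain disjoint intervals $[n,n']$ of total length at least $\theta N/20$. For each of them, with $L=n'-n$ and some integral $m\in H$, we have
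\begin{equation}\label{eq:pass}
\begin{gathered}
n\ge\vep_1N,\qquad L\ge\tfrac14\log(1/\eta),\qquad p_n(s)\in F,\\
\#\{j\in[n,n']:p_j(s)\notin F\}\le\vep L,\\
\|m-\lambda y\|_n\le 1,\qquad \|m-\lambda y\|_{n'}\le1,\qquad\|m-b_my\|_n\gtrsim2^{-\vep L}.
\end{gathered}
\end{equation}
The last inequality comes from the maximality of the run. We call such an interval a \emph{passage} of $(s,\lambda)$ with class $m$.

The number of possible families of intervals is $2^{o(1)N}$, where $o(1)\to0$ as $\eta\to0$. So it suffices to bound the mass for one family $n_1<n_1'<\dots<n_l<n_l'$, with an exponent independent of $\eta$.

\smallskip\noindent\textbf{The recursion.}
Let $\mathcal C_i$ consist of the pairs $(\Theta',m)$ with the following property: $\Theta'$ has level $n_i'$, and some $(s,\lambda)\in\Theta'\times[-\Lambda,\Lambda]$ has the first $i$ passages, the last one with class $m$. Put
\[Z_0=1,\qquad Z_i=\sum_{(\Theta',m)\in\mathcal C_i}\int_{\Theta'}S^s_{n_i'}(b_m(s))\,ds.\]
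The mass in question is $\lesssim Z_l$. Let $F'\subset\mathcal M\setminus\mathcal N$ be a compact neighbourhood of $F$. By Lemma~\ref{lem:dist}, if $(\Theta',m)\in\mathcal C_i$, then every $s\in\Theta'$ satisfies the norm bounds in \eqref{eq:pass} up to constants. Moreover, it has at most $2\vep L_i$ levels of $[n_i,n_i']$ outside $F'$.

Fix $\Theta$ of level $n_i$, and consider the classes $m$ with $(\Theta',m)\in\mathcal C_i$ for some $\Theta'\subset\Theta$. They satisfy $\|m-b_my\|_{n_i}\lesssim1$ on $\Theta$, and $b_m$ varies by $O(2^{-n_i})$ there. Since $q_{n_i}$ lies in a compact set, each interval of length $2^{-n_i}$ contains $b_m$ for only $O(1)$ of these classes. In particular, there are $O(\Lambda2^{n_i})$ of them.

For each such $m$, Proposition~\ref{prop:growth} shows that Lemma~\ref{lem:run} applies to all relevant $s$ outside a set of measure $O(2^{-\alpha L_i}|\Theta|)$. On that set we use $S_{n_i'}\le S_{n_i}$ and Lemma~\ref{lem:stab}. After decreasing $c$, we get
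\[Z_i\lesssim\sum_\Theta\sum_m\int_\Theta\big(2^{-cL_i}S^s_{n_i}(b_m(s))+4^{\vep L_i-n_i}\big)\,ds.\]
For $i>1$, each $b_m$ is within $O(2^{-n'_{i-1}})$ of some $b_{m'}$, where $(\Theta'',m')\in\mathcal C_{i-1}$ and $\Theta''\supset\Theta$. Now \eqref{eq:sum} yields
\[Z_i\le C2^{-cL_i}Z_{i-1}+C2^{-\vep_1N/4}.\]
For small $\eta$ we have $C2^{-cL_i}\le2^{-cL_i/2}\le 1/2$. Therefore $Z_l\lesssim2^{-c\theta N/40}+2^{-\vep_1N/4}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spread}]
Take $\gamma$ from Lemma~\ref{lem:flat} for $\theta/8$, and put $M=2L$ with $L$ large. Call $n$ \emph{steep} at $\lambda$ if $S_{n+L}(\lambda)\le2^{-3L/2}S_n(\lambda)$.

If there are $\theta N/2$ steep levels, then one residue class modulo $L$ contains at least $\theta N/(2L)$ of them. Fix $s$ and such a list $n_1<n_2<\cdots$. Consider the dyadic intervals of length $2^{-n_i-L}$ containing a point at which $n_1,\dots,n_i$ are steep. Let $Z_i$ be the sum of $S_{n_i+L}$ over their centres, and let $Z_0=1$. By \eqref{eq:sum}, $Z_i\le C2^{-L/2}Z_{i-1}$ with an absolute constant $C$. There are $O(L2^{N/L})$ lists. So for large $L$, the pairs with $\theta N/2$ steep levels have exponentially small mass.

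Suppose that $n$ is $M$-atomic and not steep at $\lambda$. We have
\[S_{n+L}(\lambda)\le\sigma_s(B(\lambda,2^{-n}))+2\cdot4^{-L}S_n(\lambda),\]
and the last term is at most $S_{n+L}(\lambda)/2$. Hence $S_{n+L}(\lambda)\le8S_{n+2L}(\lambda)$. For large $L$, at least half of the levels in $[n+L,n+2L)$ are then $\gamma$-flat. Thus the number of such $n$ is at most twice the number of $\gamma$-flat levels in $[0,N+2L]$, and Lemma~\ref{lem:flat} applies.
\end{proof}

\section{Decay of correlations along the curve}\label{sec:decay}

The following lemma uses Dolgopyat's method in the form given by Dyatlov and Jin \cite{DJ}. Their regularity assumptions are replaced by an assumption at most scales.

\begin{lemma}\label{lem:DJ}
For every $\kappa>0$ there is $\theta>0$ such that for every $M$ there is $\alpha>0$ with the following property for large $N$. Let $\sigma$ be a measure on $\R$ with $\sigma(\R)\lesssim1$. Let $Y$ be the set of $\lambda$ with more than $\theta N$ $M$-atomic levels in $[0,N]$. Let $O$ be a $1$-separated set of at least $2^{\kappa N}$ points in an interval of length $2^N$. Then there is a non-empty $O'\subset O$ such that, for every Borel function $w$ with $|w|\le1$,
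\[\frac1{\#O'}\sum_{o\in O'}\Big|\int\e(\lambda o)w(\lambda)\,d\sigma(\lambda)\Big|\lesssim2^{-\alpha N}+\sigma(Y).\]
\end{lemma}

\begin{proof}
We first regularize $O$ as in \cite{Bo}. Consider the tree of intervals of lengths $2^j$, where $j\geq 0$ is a multiple of a large $M_0=M_0(\kappa)$. Working up from the leaves, make the number of occupied children constant in each generation. This costs a factor $2(M_0+1)$ per generation. At least $\kappa'N$ generations then have three or more children, where $\kappa'=\kappa/(2M_0)$. Keep two non-adjacent children in these generations, and one child in the others.

We obtain $O'$ and a set $\mathcal J$ of at least $\kappa'N$ levels. For each $j\in\mathcal J$, the set $O'$ is partitioned into pairs with
\begin{equation}\label{eq:pair}
2^j\le|o-o'|\le2^{j+M_0}.
\end{equation}
Put $\theta=\kappa'/3$.

Let $\mathcal P_j$ be the partition of $\R$ into dyadic cells of length $2^{-j}$, all translated by a common number in $[0,1]$. For a cell $I$ with $\sigma(I)>0$ define
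\[A^i_I(o)=\sup_{o_1\in\R}\frac{\big|\int_I\e(\lambda o_1)w\,d\sigma\big|}{\sigma(I)\,(1+2^{-i}|o_1-o|)}.\]
This quantity increases with $i$. Its square is at most the $\sigma$-average of the corresponding squares over the cells of any subdivision of $I$.

Fix $j\in\mathcal J$, put $j^*=j+M_0+2$, and let $P$ be large. Let $I\in\mathcal P_{j^*}$. A cell $I'\in\mathcal P_{j+P}$ inside $I$ is \emph{good} if at least half of the measure of $I$ lies at distance at least $2^{-j^*-M-3}$ from $I'$. Put $W=(1-\gamma)^{-1}$ on good cells and $W=1$ on the others. Let $\E$ be the $\sigma$-average over $I'\subset I$. We claim that for a small $\gamma=\gamma(M,M_0)$ and every pair \eqref{eq:pair},
\begin{equation}\label{eq:step}
A_I^{j-P}(o)^2+A_I^{j-P}(o')^2\le(1+O(2^{-P}))\,\E\,\frac{A_{I'}^{j+P}(o)^2+A_{I'}^{j+P}(o')^2}{W}.
\end{equation}

Put $\bar A^2=\E[A_{I'}^{j+P}(o)^2/W]$. Replacing $o$ by $o'$ changes $\bar A$ by a factor $1+O(2^{-P})$. Each term on the left of \eqref{eq:step} is at most $(1+O(2^{-P}))\bar A^2/(1-\gamma)$. Let the two suprema on the left be attained at $o_1$ and $o_1'$. If $|o_1-o|>2^{j-2}$, then $A_I^{j-P}(o)\lesssim2^{-P}\bar A$ and \eqref{eq:step} holds. The same applies to $o_1'$. Otherwise $d=o_1'-o_1$ satisfies $2^{j-1}\le|d|\le2^{j+M_0+1}$.

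Let $\lambda_{I'}$ be the centre of $I'$, and let $Z$ be the average of $\e(\lambda o_1)w$ over $I'$. The function $v\mapsto\int_{I'}\e((\lambda-\lambda_{I'})v)w\,d\sigma$ has spectrum in $[-2^{-j-P},2^{-j-P}]$. By Bernstein's inequality, the average of $\e(\lambda o_1')w$ over $I'$ is $\e(\lambda_{I'}d)Z+O(2^{-P}A^{j+P}_{I'}(o))$. So, up to an error $O(2^{-P}\bar A^2)$, the left side of \eqref{eq:step} is at most
\[|\E Z|^2+|\E\,\e(\lambda_{I'}d)Z|^2\le\big(\E W+|\E\, W\e(\lambda_{I'}d)|\big)\,\E\frac{|Z|^2}W.\]
Let $\pi_0$ be the probability of the good cells. Since $|d|\,|I|\le1/2$, taking two independent cells gives $1-|\E\,\e(\lambda_{I'}d)|^2\gtrsim4^{-M-M_0}\pi_0$. For small $\gamma$, the factor in parentheses is thus at most $2+O(\gamma\pi_0)-c\pi_0\le2$. This proves \eqref{eq:step}.

Let $\lambda\notin Y$. For some residue class modulo $2P$, there are at least $\kappa'N/(4P)$ levels $j\in\mathcal J$ in that class for which $j^*+2$ is not $M$-atomic at $\lambda$. Splitting $w$ into $2P+1$ pieces, we may assume that it vanishes outside a set $Y'\subset\R\setminus Y$ on which this class is fixed. Average \eqref{eq:step} over the pairs, and iterate over the $j\in\mathcal J$ in the class. This gives
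\[\frac1{\#O'}\sum_{o\in O'}\Big|\int\e(\lambda o)w\,d\sigma\Big|^2\lesssim(1+O(2^{-P}))^{N/P}\int_{Y'}(1-\gamma)^{k(\lambda)}\,d\sigma(\lambda),\]
where $k(\lambda)$ is the number of steps at which $\lambda$ lies in a good cell.

If $j^*+2$ is not $M$-atomic at $\lambda$, and $\lambda$ is in the middle half of its $\mathcal P_{j^*}$-cell, then its cell at step $j$ is good. For a uniformly random translation of the grid, the middle-half conditions are independent and have probability $1/2$. So for some translation the integral is $\lesssim(1-\gamma/2)^{\kappa'N/(4P)}$. As $\gamma$ does not depend on $P$, the lemma follows by taking $P$ large.
\end{proof}

Next we show that an integral cycle with very small vertical period also has small horizontal period.

\begin{lemma}\label{lem:rel}
There is $\kappa_0>0$ such that for every large $N$ there are $2\mathsf g+1$ integers $k\in[\kappa_0N,N/10]$ with the following property. Every $s$ outside an exponentially small set belongs, for one of these $k$, to an interval $\Theta$ of level $n=N-k$ satisfying $(i)$ and $(ii)$ below. Here $x_0,y_0,x_0'$ denote the values at $s_\Theta$.
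\begin{itemize}
\item[$(i)$] $\|x_0'-\tau y_0\|_n\lesssim2^{n-2k}$, where $\tau=\Omega(x_0,x_0')/\Omega(x_0,y_0)\asymp1$.
\item[$(ii)$] If $c\in H_1(X;\Z)$, $\|c\|_n\le4^k$ and $|y_0(c)|\le3$, then $|x_0(c)|\le2^{-n-k/2}\|c\|_n$.
\end{itemize}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:rec} and \eqref{eq:gap}, outside an exponentially small set we have $\|x_0'-\tau y_0\|_n\lesssim2^{(1-c_0)n}$ for a fixed $c_0>0$. So $(i)$ holds whenever $k/N$ is small enough. Choose
\[l_0<k_0<l_1<\dots<k_{2\mathsf g}<l_{2\mathsf g+1}\]
as integer parts of fixed small multiples of $N$, with successive ratios at least $100\mathsf g$.

Let $W_i(s)$ be the real span of the integral cycles $c$ with $\|c\|_{N,s}\le2^{l_i}$ and $|y(s)(c)|\le2i+2$. These spaces increase, so $W_i(s)=W_{i+1}(s)$ for some $i\le2\mathsf g$. Put $k=k_i$ and $n=N-k$, and let $\Theta\ni s$ have level $n$. Let $W$ be the span of the integral cycles with $\|c\|_{n,s_\Theta}\le4^k$ and $|y_0(c)|\le2i+3$. On these cycles, and on those defining $W_i(s)$, the classes $y(s)$ and $y_0$ differ by $o(1)$. Hence
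\[W_i(s)\subset W\subset W_{i+1}(s).\]
So $W=W_i(s)$, although $W$ depends only on $i$ and $\Theta$. We may assume $W\ne0$.

Let $w$ be a primitive integral multivector defining $W$. It is the exterior product of some cycles defining $W_i(s)$, divided by a non-zero integer. Writing $\iota$ for contraction, we obtain
\[\|w\|_{N,s}\le2^{k/50},\qquad\|\iota_{y_0}w\|_{N,s}\lesssim2^{k/50}.\]
Taylor's formula at $s_\Theta$ gives
\[x_0+(s-s_\Theta)\tau y_0=x(s)-(s-s_\Theta)(x_0'-\tau y_0)+O(16^{-n}),\]
with the error measured at level $0$. By $(i)$, each term on the right has norm $O(2^{-N})$ at level $N$. Therefore
\[\|\iota_{x_0}w\|_{N,s}\lesssim2^{k/50-N}.\]

The multivector $\iota_{x_0}w$ depends only on $i$ and $\Theta$. By Lemma~\ref{lem:sub}$(ii)$ and Poincar\'e duality, we may discard an exponentially small set of $s$ and conclude that $\|\iota_{x_0}w\|_n\lesssim2^{k/5-N}$. By Proposition~\ref{prop:rec} and Remark~\ref{rem:thick}, we may also assume $\|w\|_n\ge2^{-k/5}$. The restriction of $x_0$ to $W$ then has norm $\|\iota_{x_0}w\|_n/\|w\|_n\le2^{-n-k/2}$. This proves $(ii)$.
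\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
By polarization, it suffices to treat $g=f$, with $f$ as in Section~\ref{sec:spec}. Let $2^N\le t<2^{N+1}$. Apply Lemma~\ref{lem:DJ} with $\kappa=\kappa_0/4$, and Proposition~\ref{prop:spread} with the resulting $\theta$. By Markov's inequality, there is $\alpha>0$ such that, outside an exponentially small set of $s$, the bound in Lemma~\ref{lem:DJ} for $\sigma_s$ is $O(2^{-\alpha N})$. Call these $s$ \emph{regular}.

Put $\vep=2^{-\delta N}$, with $\delta$ to be chosen small. Write $U\lessapprox V$ if $U\lesssim\vep^{-C}V$ with $C$ independent of $\delta$. By Lemma~\ref{lem:rel} and Proposition~\ref{prop:rec}, it is enough to consider intervals $\Theta$ of level $n=N-k$ that satisfy Lemma~\ref{lem:rel}$(i)$, $(ii)$ and $\sys\Theta\ge\vep$. Divide $\Theta$ into intervals $\Theta'$ of relative length about $\vep^{C_1}$, with $C_1$ large. We may assume that $\Theta'$ contains a regular parameter $s_*$.

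\smallskip\noindent\textbf{Local correlations.}
By Remark~\ref{rem:thick}, the surface $q_n(s_*)$ has a triangulation with edges of length $\lessapprox1$ and triangles of area $\gtrsim1$. Choose disjoint squares $R_i$ with horizontal and vertical sides of common length $\ell\le 1$, where $1\lessapprox\ell$. We take them at distance at least $\ell$ from the edges and covering all but $\vep$ of the area. Their number is $\lessapprox1$. For large $C_1$, the triangulation persists on $\Theta'$. We define $R_i(s)$ by keeping its position fixed relative to one vertex of its triangle.

Let $u\in[0,2^n\ell]$ be the height in a square, measured in flow time. Let $\psi(u)\in[0,1]$ vanish at both ends, equal $1$ outside a proportion $\vep$ of the heights, and satisfy $|\psi'|\lessapprox2^{-n}$. Let $f_i(u)$ be $\psi(u)$ times the average of $f$ at height $u$ in $R_i(s_*)$, extended by zero to $\R$. By Lemma~\ref{lem:dist}$(iv)$, for every $s\in\Theta'$ the function equal to $f_i(u)$ on $R_i(s)$ and to zero elsewhere is within $O(\vep^{1/2})$ of $f$ in $L^2$. Put
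\[B_{ij}(o)=2^{-n}\int f_j(u+o)\overline{f_i(u)}\,du.\]

The image under $\varphi^s_t$ of a vertical segment crossing $R_i(s)$ overlaps at most two crossings of squares. Each overlap contributes $2^nB_{ij}(o)$, for some $j$ and $o$, to the integral along that segment. The squares have width $2^{-n}\ell$ on $q(s)$. Consequently, if
\begin{equation}\label{eq:bad}
|\Cor_s(f,f;t)|\ge C\vep^{1/2},
\end{equation}
then there are $i,j,o$ with $1\lessapprox|B_{ij}(o)|$ such that $\varphi^s_t$ takes a point of $R_i(s)$ at some height $u$ to a point of $R_j(s)$ at height $u+o$. We say that $s$ \emph{realizes} $(i,j,o)$.

\smallskip\noindent\textbf{There are few such offsets $o$.}
Apply \eqref{eq:test} on $q(s_*)$ to $\psi(u)\e(\lambda u)\mathbf 1_{R_i}$. It gives $|\widehat f_i(\lambda)|\lessapprox2^nS^{s_*}_n(\lambda)^{1/2}$. Thus $B_{ij}(o)=\int\e(\lambda o)h(\lambda)\,d\lambda$, where $|h|\lessapprox2^nS_n^{s_*}$. The function $2^nS_n^{s_*}$ is the density of the convolution of $\sigma_{s_*}$ with $2^n(1+4^nv^2)^{-1}dv$. Therefore
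\[B_{ij}(o)=\int\frac{2^n\e(vo)}{1+4^nv^2}\Big(\int\e(\lambda o)w_v(\lambda)\,d\sigma_{s_*}(\lambda)\Big)dv,\qquad|w_v|\lessapprox1.\]
Suppose that $2^{\kappa N}$ $1$-separated offsets satisfied $1\lessapprox|B_{ij}(o)|$. Averaging over the subset $O'$ from Lemma~\ref{lem:DJ} would give $1\lessapprox2^{-\alpha N}$, which is false for small $\delta$. Hence these offsets are covered by $O(2^{\kappa N})$ unit intervals.

\smallskip\noindent\textbf{Few parameters realize a given offset.}
Suppose that $s,s'\in\Theta'$ realize $(i,j,o)$ and $(i,j,o')$, with $|o-o'|\le1$. Close the two orbit segments through the chosen vertices, using a fixed edge path depending only on $i,j$. We obtain $c,c'\in H_1(X;\Z)$ with
\[\|c\|_n\lessapprox2^k,\qquad|x(s)(c)|\lessapprox2^{-n},\qquad|y_0(c)-(t-o+h_{ij})|\le1,\]
and similarly for $c'$. Here $h_{ij}$ depends only on $i,j$, and $|h_{ij}|\lessapprox2^n$. Taylor's formula and Lemma~\ref{lem:rel}$(i)$ give
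\[|x_0(c)+\tau t(s-s_\Theta)|\lessapprox2^{-n},\qquad|x_0(c')+\tau t(s'-s_\Theta)|\lessapprox2^{-n}.\]
On the other hand, $|y_0(c-c')|\le3$. So Lemma~\ref{lem:rel}$(ii)$ gives $|x_0(c-c')|\lessapprox2^{-n+k/2}$. It follows that
\[|s-s'|\lessapprox4^{-n}2^{-k/2}.\]

Thus the proportion of $s\in\Theta'$ satisfying \eqref{eq:bad} is $\lessapprox2^{\kappa N-k/2}\le2^{-\kappa N}$. For small $\delta$ this is exponentially small. Since correlations are bounded, \eqref{eq:crit} follows, with a smaller exponent.
\end{proof}

\section{Convergence to equilibrium for the billiard flows}\label{sec:bill}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Let $q$ be the unfolding of $P$, and let $d$ be the least common denominator. The surface $q$ has an affine automorphism whose derivative is the rotation by $2\pi/d$. For our values of $d$, the algebraic number $\zeta=2\cos(2\pi/d)$ is irrational. In particular, $q$ is not a torus.

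Let $R$ be the action of this automorphism on $H^1(X;\Z)$. The operator $R+R^{-1}-\zeta$ annihilates $x$ and $y$. By Liouville's inequality, there is $A$ such that for all integral $m\ne0$,
\[\|r_m\|\gtrsim\|(R+R^{-1})m-\zeta m\|\gtrsim\|m\|^{-A}.\]
So the circle of rotations of $q$ is Diophantine. It is twisting because $x'=\pm y$ along it. Now apply Theorem~\ref{thm:crit}.
\end{proof}

\begin{remark}
Liouville's inequality also applies directly to any translation surface whose absolute periods are algebraic and whose plane $\operatorname{span}(x,y)$ contains no non-zero integral class. The conclusion of Theorem~\ref{thm:poly} holds for all such surfaces.
\end{remark}

We return to a nibbled ellipse and recall what we need from \cite[Proposition 5.1 and Theorem 5.6]{Fr}. After removing finitely many points, the range of $s$ is a finite union of open intervals $J_0$. On each of them, the polygons of Section~\ref{sec:change} are glued from staircases in a fixed pattern. The coordinates of the steps form finite sets $\mathscr X,\mathscr Y$ of positive analytic functions on $J_0$, given by elliptic integrals. The functions in $\mathscr X\cup\mathscr Y$ are linearly independent. Moreover, there is a positive function $\ell$ such that, after reversing $s$ if necessary,
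\begin{equation}\label{eq:mono}
(\mathbf x/\ell)'\ge0,\qquad(\mathbf y/\ell)'<0\qquad(\mathbf x\in\mathscr X,\ \mathbf y\in\mathscr Y).
\end{equation}
Fix $J_0$ and a connected component, and let $q(s)$ be the translation surface defined by \eqref{eq:action}. If the polygon has no reflex corner, it is a rectangle or a cylinder, and $q(s)$ is a torus. Otherwise $q(s)$ has genus at least two.

\begin{proposition}\label{prop:nib}
We have $y'=-x$ and $\Omega(x,x')\ne0$ on $J_0$. If the genus is at least two, the curve is twisting and Diophantine on every compact subinterval avoiding a discrete subset of $J_0$.
\end{proposition}

\begin{proof}
Write a real relative class $\gamma$ in terms of the sides of the staircases. Then
\begin{equation}\label{eq:per}
4x(\gamma)=\sum n_{\mathbf x}\mathbf x-\sum n_{\mathbf y}\mathbf y,\qquad y(\gamma)=\sum n_{\mathbf x}\tilde{\mathbf x}+\sum n_{\mathbf y}\tilde{\mathbf y}.
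\end{equation}
The tilde means that the factor $|\lambda-s|/2$ is inserted in the elliptic integral. Differentiation gives $\tilde{\mathbf x}'=-\mathbf x/4$ and $\tilde{\mathbf y}'=\mathbf y/4$, so $y'=-x$. If $x(\gamma)\equiv0$, then all coefficients vanish and $y(\gamma)\equiv0$. This proves Definition~\ref{def:twist}$(ii)$.

For an orbit segment, the coefficients in \eqref{eq:per} count crossings of sides with non-negative weights, up to a bounded contribution from the endpoints \cite[Lemmas 3.3 and 3.4]{Fr}. Since $\xi_2$ increases at a positive speed, $\sum n_{\mathbf y}$ is comparable to the length for long segments. When $x(\gamma)=0$, we have $x'(\gamma)=\ell\cdot(x(\gamma)/\ell)'$. So \eqref{eq:mono} shows that $x'$ is positive on all asymptotic cycles. In particular, $\Omega(x,x')\neq0$.

The same argument shows that $x'$ is positive on all sufficiently long vertical saddle connections, uniformly on compact subintervals of $J_0$. The shorter ones belong to finitely many classes. For each of these, $y(\gamma)\ne0$, so $x(\gamma)$ is a non-zero analytic function. It therefore has finitely many zeros in the subinterval. This proves Definition~\ref{def:twist}$(i)$ outside a discrete set.

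Each horizontal or vertical chord of the polygon unfolds to a closed curve. Consider the vertical chords on the two sides of a step. Their lengths are two distinct elements of $\mathscr Y$ if $s<b$, and two distinct sums of two elements of $\mathscr Y$ if $s>b$. Together with the length of a horizontal chord, they give three linearly independent absolute periods of $x$.

It follows that the absolute classes $x,x',y$ are linearly independent for generic $s$. Indeed, otherwise $y'=-x$ would force the plane $\operatorname{span}(x,y)$ to be constant. Now suppose that a real class $v$ has $r_v\equiv0$. Differentiating \eqref{eq:dec} gives
\begin{equation}\label{eq:diff}
(a_v'-b_v)x+a_vx'+b_v'y=0.
\end{equation}
Hence $a_v=b_v=0$, and so $v=0$. On every compact subinterval $J$, the quantity $\max_J\|r_v\|$ is therefore a norm on $H^1(X;\R)$. This gives the Diophantine condition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
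Let $\mathscr E$ consist of the endpoints of the intervals $J_0$ and the discrete sets from Proposition~\ref{prop:nib}. It is closed and countable. It suffices to treat one component over a compact interval $J\subset J_0\setminus\mathscr E$. Since $f$ and $g$ vanish over $\partial\mathcal D$, they define Lipschitz functions on $X\times J$. In genus at least two, the estimate follows from Theorem~\ref{thm:crit}.

In genus one, expand $f$ and $g$ in the characters $\e(\int a_m\,dx+b_m\,dy)$ with $m\in H^1(X;\Z)$. The modes with $\|m\|>t^\vep$ contribute $O(t^{-\vep})$. Every other non-zero mode contributes $\int_J\psi_m(s)\e(tb_m(s))\,ds$, with $\psi_m$ Lipschitz. By \eqref{eq:diff} and $\Omega(x,x')\ne0$, the analytic function $b_v$ is non-constant for every real $v\ne0$. These functions form a finite-dimensional space. Van der Corput's lemma therefore bounds the integral by $O(t^{-\delta_1}\|\psi_m\|_{\Lip})$, with a fixed $\delta_1>0$. Taking $\vep$ small gives the required estimate.

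The weak convergence follows by density, since $\mathscr E$ is closed and has measure zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We may assume $\delta<1$. For a nibbled ellipse, the correlation estimate and the separation of the $t_k$ give
\[\Big\|\frac1K\sum_{k\le K}f\circ b_{t_k}-Ef\Big\|_{L^2(\mathcal S_I)}^2\lesssim K^{-\delta}.\]
The same holds on the whole phase space of a polygon. The averages therefore converge almost everywhere along $K=j^{L}$, for an integer $L>1/\delta$. Since $f$ is bounded, they converge along all $K$. Taking countably many functions $f$ and sets $I$ proves $(i)$.

For $(ii)$, integrate \eqref{eq:crit} over $t\in[0,T]$ and apply the Borel--Cantelli lemma along $T=2^j$. This gives the claim with $\delta'=\delta/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACF} F.~Arana-Herrera, J.~Chaika, G.~Forni, \emph{Weak mixing in rational billiards}, preprint, 2024.

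\bibitem{AF} A.~Avila, G.~Forni, \emph{Weak mixing for interval exchange transformations and translation flows}, Ann. of Math. 165 (2007).

\bibitem{AG} A.~Avila, S.~Gou\"ezel, \emph{Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichm\"uller flow}, Ann. of Math. 178 (2013).

\bibitem{AGY} A.~Avila, S.~Gou\"ezel, J.-C.~Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006).

\bibitem{Bo} J.~Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. 112 (2010).

\bibitem{BS} A.~Bufetov, B.~Solomyak, \emph{H\"older regularity for the spectrum of translation flows}, J. \'Ec. polytech. Math. 8 (2021).

\bibitem{CE} J.~Chaika, A.~Eskin, \emph{Every flat surface is Birkhoff and Oseledets generic in almost every direction}, J. Mod. Dyn. 9 (2015).

\bibitem{CH} J.~Chaika, P.~Hubert, \emph{Circle averages and disjointness in typical translation surfaces on every Teichm\"uller disc}, Bull. Lond. Math. Soc. 49 (2017).

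\bibitem{DR} V.~Dragovi\'c, M.~Radnovi\'c, \emph{Pseudo-integrable billiards and arithmetic dynamics}, J. Mod. Dyn. 8 (2014).

\bibitem{DJ} S.~Dyatlov, L.~Jin, \emph{Dolgopyat's method and the fractal uncertainty principle}, Anal. PDE 11 (2018).

\bibitem{EMM} A.~Eskin, M.~Mirzakhani, A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $SL(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015).

\bibitem{Fi} S.~Filip, \emph{Zero Lyapunov exponents and monodromy of the Kontsevich--Zorich cocycle}, Duke Math. J. 166 (2017).

\bibitem{Fo02} G.~Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).

\bibitem{Fo22} G.~Forni, \emph{Twisted translation flows and effective weak mixing}, J. Eur. Math. Soc. 24 (2022).

\bibitem{Fr} K.~Fr\k{a}czek, \emph{Recurrence for smooth curves in the moduli space and application to the billiard flow on nibbled ellipses}, arXiv:1904.12715.

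\bibitem{FSU} K.~Fr\k{a}czek, R.~Shi, C.~Ulcigrai, \emph{Genericity on curves and applications: pseudo-integrable billiards, Eaton lenses and gap distributions}, J. Mod. Dyn. 12 (2018).

\bibitem{Ka} A.~Katok, \emph{Interval exchange transformations and some special flows are not mixing}, Israel J. Math. 35 (1980).

\bibitem{KMS} S.~Kerckhoff, H.~Masur, J.~Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124 (1986).

\bibitem{MW02} Y.~Minsky, B.~Weiss, \emph{Nondivergence of horocyclic flows on moduli space}, J. Reine Angew. Math. 552 (2002).

\bibitem{MW14} Y.~Minsky, B.~Weiss, \emph{Cohomology classes represented by measured foliations, and Mahler's question for interval exchanges}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem{Th} D.~Thomine, \emph{Keplerian shear in ergodic theory}, Ann. H. Lebesgue 3 (2020).

\bibitem{Ve} W.~Veech, \emph{The metric theory of interval exchange transformations I. Generic spectral properties}, Amer. J. Math. 106 (1984).

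\bibitem{Wr} A.~Wright, \emph{The field of definition of affine invariant submanifolds of the moduli space of abelian differentials}, Geom. Topol. 18 (2014).

\end{thebibliography}

\end{document}
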